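\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\F{\mathbb F}
\def\D{\mathcal D}\def\N{\mathcal N}\def\U{\mathcal U}
\def\A{\mathcal A}\def\B{\mathcal B}\def\cC{\mathcal C}\def\cZ{\mathcal Z}
\def\cO{\mathcal O}\def\cT{\mathcal T}\def\hC{\widehat{\mathbb C}}\def\hN{\widehat N}

\begin{document}

\title{Dirichlet functions and the Alexander polynomials in a knot concordance class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Alexander polynomial of a minimal hyperbolic fibered knot divides the Alexander polynomial of every knot topologically concordant to it. If the knot is concordant to a connected sum, its polynomial divides that of one summand. The theorem extends to connected sums of such knots, including algebraically slice ones. This determines their concordance genera. It also shows that the hyperbolic strongly quasipositive fibered knots of genus greater than $g$ are linearly independent modulo all knots of genus at most $g$. The proof extracts a Kleinian group from the $L^2$-cohomology of a residually solvable cover of a doubled concordance exterior.
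\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that certain knots are algebraically the smallest members of their topological concordance classes. We work with oriented knots in $S^3$ and locally flat concordances. We write $\cC$ for the concordance group, $-K$ for the reversed mirror image of $K$, and $\Delta_K$ for the Alexander polynomial.

How much of $\Delta_K$ must survive in a knot concordant to $K$? The factors detected by Levine's algebraic concordance class \cite{Le} survive, but this says nothing when $K$ is algebraically slice. The obstructions of Casson--Gordon \cite{CG1}, Cochran--Orr--Teichner \cite{COT} and Cha \cite{Cha} see further. They have mostly been applied to satellites built so that signatures can be computed, as in Livingston's algebraically slice knots of large concordance genus \cite{Li}. Much more is known for ribbon concordances. Write $K\le J$ if there is a ribbon concordance from $J$ down to $K$ in the sense of Gordon \cite{Go}.

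\begin{theorem}[Gilmer \cite{Gi}]
If $K\le J$, then $\Delta_K$ divides $\Delta_J$.
\end{theorem}

It is not known whether a smooth concordance class always has a least element for this order; see \cite[\S1]{AR}. The polynomial of a least element would divide all other polynomials in its class. Our main result proves this divisibility for a large family of fibered knots. It holds in the topological category, with no hypothesis on the concordance or on the other knot.

Call a fibered knot \emph{minimal} if its monodromy extends over no nontrivial compression body with connected inner boundary. By Casson--Gordon \cite{CG2}, this means that no other fibered knot lies below it in the homotopy version of Gordon's order, and by Agol--Ren the condition is decidable \cite[Theorem 1.7, Corollary 1.11]{AR}. Strongly quasipositive fibered knots are minimal \cite[Lemma 2]{Ba}. They include L-space knots and closures of positive braids.

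\begin{theorem}\label{main}
Let $K=K_1\#\cdots\#K_l$, where the $K_j$ are minimal hyperbolic fibered knots and $K_j\ne-K_k$ for $j\ne k$. Let $J_1,\dots,J_m$ be arbitrary knots. If $K$ is concordant to $J_1\#\cdots\#J_m$, then there is a map $\sigma\colon\{1,\dots,l\}\to\{1,\dots,m\}$ such that
\[
\prod_{\sigma(j)=i}\Delta_{K_j}\quad\text{divides}\quad\Delta_{J_i}\qquad\text{for every }i.
\]
In particular, $\Delta_K$ divides $\Delta_J$ for every knot $J$ concordant to $K$.
\end{theorem}

Thus a concordance can neither remove a factor of $\Delta_{K_j}$ nor distribute its factors among several summands. Since $\deg\Delta_K=2g(K)$ and $\deg\Delta_J\le 2g(J)$, we obtain:

\begin{corollary}
For $K$ as in Theorem \ref{main}, every knot concordant to $K$ has genus at least $g(K)$.
\end{corollary}

Let $\cC_g\subset\cC$ be the subgroup generated by all knots of genus at most $g$.

\begin{corollary}\label{indep}
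Let $K$ be as in Theorem \ref{main}. If some $K_j$ has genus greater than $g$, then $K\notin\cC_g$. In particular, the hyperbolic strongly quasipositive fibered knots of genus greater than $g$ are linearly independent in $\cC/\cC_g$.
\end{corollary}

For the second sentence, recall that a nontrivial strongly quasipositive knot has positive Ozsv\'ath--Szab\'o invariant $\tau$, so it is not the inverse of another one.

For an example, fix $g\ge2$. Misev \cite{Mis} found infinitely many hyperbolic strongly quasipositive fibered knots $K_1,K_2,\dots$ with the Seifert form of $T(2,2g+1)$. The knots $K_n\#-K_1$, $n>1$, are algebraically slice. Yet every knot concordant to one of them has Alexander polynomial divisible by $\Delta_{T(2,2g+1)}^2$, and they span a subgroup $\Z^\infty$ of $\cC_g/\cC_{g-1}$.

The closest earlier results are those of Casson--Gordon \cite{CG2}, Miyazaki \cite{Miy}, Baker \cite{Ba} and Agol--Ren \cite{AR}. They compare two fibered knots and assume a homotopy ribbon disk or concordance. We remark that we do not construct a ribbon concordance from $J$ to $K$, and that we do not treat summands $K_j$ which are torus knots or satellites.

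We use the solvable coefficient systems of \cite{COT,Cha}, but we compute no signatures. We double the exterior of a concordance along the exteriors of the $J_i$, so that its boundary becomes a surface bundle. The $L^2$-cohomology of the double restricts to a Lagrangian on a cover of the fiber. This Lagrangian consists of limits of differentials of functions of finite energy, and those functions can be composed with Lipschitz maps. That suffices to run the Dirichlet principle proof of Koebe's uniformization of planar surfaces. The result is a Kleinian group, and then a compact 3-manifold over which the monodromy extends. The treatment of $\ell^2$-classes as functions has precedents, for example in \cite{BP}. Our analysis of the 3-manifold follows the approach of Bonahon \cite{Bo}.

Section \ref{coeff} sets up the coefficients. Sections \ref{unif} and \ref{compact} construct the Kleinian group and the 3-manifold. Sections \ref{cusps} and \ref{handle} show that a compression in this 3-manifold yields a compression of the monodromy with connected inner boundary. Section \ref{double} proves Theorem \ref{main}. Manifolds are oriented, and 4-manifolds are topological.

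\section{Residually solvable coefficient systems}\label{coeff}

In this section we define our coefficient systems and show that exactly half of the homology of a fiber survives in them.

\subsection{Skew fields}

For a countable group $G$, let $\N G\subset\U G$ be the von Neumann algebra and the algebra of affiliated operators. Let $\D(G)$ be the division closure of $\Q G$ in $\U G$. We use the following facts, for locally indicable $G$.

\begin{itemize}
\item[(D1)] $\D(G)$ is a skew field closed under the involution, and it computes von Neumann ranks \cite[Theorem 1.1]{JL}. Hence a subspace of $\D(G)^k$ determines a Hilbert submodule of $\ell^2(G)^k$ of the same dimension, whose projection has entries in $\D(G)\cap\N G$.
\item[(D2)] If finitely generated marked groups converge to a locally indicable group, then the von Neumann ranks of any fixed group ring matrix converge to its rank over the limit \cite[Theorem 1.5]{JL}.
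\item[(D3)] If $G/Q$ is poly-torsion-free-abelian (PTFA), then the crossed product $\D(Q)*(G/Q)$ is an Ore domain with quotient field $\D(G)$ \cite[Chapter 10]{Lu}.
\item[(D4)] Countably many elements of $\U G$ become bounded after multiplication by a single projection of trace arbitrarily close to $1$ \cite[Chapter 8]{Lu}.
\end{itemize}

\begin{lemma}\label{support}
Let $H\le G$. Each $x\in\D(G)\cap\N H$ lies in $\N A$ for some finitely generated $A\le H$.
\end{lemma}

\begin{proof}
For $A\le G$, the group $\Xi_A=\Z[G/A]\rtimes G$ is locally indicable. Let $a\in\Xi_A$ be the basis element given by the trivial coset. Comparing Fourier coefficients, an element of $\N G$ commutes with $a$ exactly when it lies in $\N A$.

Write $x=uM^{-1}v$ with matrices over $\Q G$. Then $xa-ax=u'M'^{-1}v'$, where $M'=M\oplus M$, $u'=(u,-au)$ and $v'=(va,v)^T$. So $x$ commutes with $a$ exactly when $\left(\begin{smallmatrix}M'&v'\\u'&0\end{smallmatrix}\right)$ has the same rank as $M'$.

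Let $A$ increase through finitely generated subgroups exhausting $H$. The subgroups of $\Xi_A$ generated by $a$ and the supports of $u,M,v$ converge to the corresponding subgroup of $\Xi_H$. The ranks are integers, so by (D2) they eventually equal the rank over $\Xi_H$.
\end{proof}

\subsection{Fillings of a surface bundle}

Let $\phi$ be an orientation preserving diffeomorphism of a closed connected surface $\Sigma$ of genus $g\ge2$. A \emph{filling} of its mapping torus is a compact connected 4-manifold $W$ bounded by the mapping torus, together with an extension of the fiber class to $\pi_1W\to\Z$. We require that the associated infinite cyclic cover $X$ has finite dimensional rational homology. Fix a filling, and let $t$ be the deck transformation.

By Milnor duality \cite{Mi}, $(X,\Sigma)$ satisfies 3-dimensional Poincar\'e duality over $\Q$. Thus $\Sigma$ bounds a rational fundamental class $[X]$, and $H_1(\Sigma;\Q)\to H_1(X;\Q)$ has rank $g$.

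Let $\pi^{(n)}$ be the \emph{rational} derived series of $\pi=\pi_1X$, and put
\[
G_n=\pi/\pi^{(n)},\qquad \pi^{(\omega)}=\textstyle\bigcap_n\pi^{(n)},\qquad G=\pi/\pi^{(\omega)}.
\]
The $G_n$ are PTFA, $G$ is locally indicable, and $t$ acts on all of them. Write $\D=\D(G)$ and $\D_n=\D(G_n)$.

Fix a nonprincipal ultrafilter, to which ``almost all $n$'' will refer. By (D2), a matrix over $\Q G$ has the same rank over $\D$ and over $\D_n$ for large $n$. An epic skew field is determined by its rank function \cite[Theorem 4.4.1]{Co}. So $\D$ embeds in the ultraproduct of the $\D_n$, compatibly with $\Q G$ and $t$. Any finite set of identities in $\D$ therefore \emph{specializes} to $\D_n$ for almost all $n$.

\begin{lemma}\label{half}
\begin{enumerate}
\item $H_*(X;\D)$ has a finite basis, which specializes to a basis of $H_*(X;\D_n)$ for almost all $n$.
\item $H_1(X;\D)\to H_1(G;\D)$ is an isomorphism.
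\item $H_1(\Sigma;\D)$ has dimension $2g-2$, and the kernel $L$ of its map to $H_1(G;\D)$ has dimension $g-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On $C_*(W;\Q[t^{\pm1}])$ some nonzero polynomial is null-homotopic. Lift the homotopy to a map $h$ over $\Q[G_n\rtimes\Z]$. Since PTFA groups lie in Strebel's class $D(\Q)$ \cite{St}, the map $\partial h+h\partial$ is injective. Hence $W$ is acyclic over the quotient field, which means that $H_*(X;\D_n)$ is finite dimensional.

Now $H_*(X;\D)$ is computed by a finite free complex over the principal ideal domain $R=\D[t^{\pm1}]$. Diagonalize this complex. The change of basis specializes for almost all $n$ and preserves the degrees of the diagonal entries. This gives (1).

(2) The map is onto, and its kernel is spanned by loops in $\pi^{(\omega)}$. Such a loop is zero in every $H_1(X;\Q G_n)$. Its coordinates specialize to zero, so they are zero.

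(3) The image of $\pi_1\Sigma$ in $G$ is infinite, which gives the first dimension. Duality for $W$ and the universal coefficient theorem over $R$ give $\dim H_i(X,\Sigma;\D)=\dim H_{3-i}(X;\D)$. Break the exact sequence of $(X,\Sigma)$ at $H_1(\Sigma;\D)$ and take alternating sums of dimensions. The kernel and the image there have equal dimension.
\end{proof}

\section{Uniformization by Dirichlet functions}\label{unif}

In this section we turn Lemma \ref{half} into a Kleinian group.

\subsection{The Lagrangian of exact forms}

Give $\Sigma$ a Riemannian metric and a triangulation. Let $\Omega\to\Sigma$ be the $G$-cover, which is usually disconnected, and choose a lift of each cell. A function $u\colon G\to\C$ is \emph{Dirichlet} if
\[
\sum_{\gamma\in G}|u(\gamma\delta)-u(\gamma)|^2<\infty\qquad\text{for every }\delta\in G.
\]
Dirichlet functions modulo constants are the 1-cocycles of $G$ with values in $\ell^2G$. Let $\hat u$ be the piecewise linear function on $\Omega$ that takes the value $u(\gamma)$ at the $\gamma$-translate of each chosen vertex. Define
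\[
\B=\{\hat u+w: u\text{ Dirichlet},\ w\in W^{1,2}(\Omega)\},\qquad \A=\overline{d\B}\subset L^2\Omega^1.
\]
Here $L^2\Omega^1$ is the space of complex square integrable 1-forms on $\Omega$. Both spaces are independent of the choices and invariant under $G$ and $t$.

The space $\B$ is closed under composition with Lipschitz maps $\Psi\colon\C^k\to\C$. Indeed $\Psi\circ u$ is Dirichlet, and $\Psi(\hat u+w)-\widehat{\Psi\circ u}$ lies in $W^{1,2}(\Omega)$.

Let $Z\subset C^1(\Sigma;\ell^2G)$ be the Hilbert module determined by the $\D$-cocycles that annihilate $L$. These cocycles span the $\U G$-cocycles whose classes extend over $G$. By (D4), $Z$ is the closed span of the $\delta\hat u$ and the coboundaries of $\ell^2$-cochains. The $L^2$ de Rham theorem \cite{Do} thus identifies $Z/\overline{\delta C^0}$ with $\A/\overline{dC_c^\infty}$.

\begin{lemma}\label{lag}
We have $\int_\Omega\alpha\wedge\beta=0$ for $\alpha,\beta\in\A$, and $L^2\Omega^1=\A\oplus*\A$. The map $\alpha\mapsto\alpha^{0,1}$ is an isomorphism from $\A$ onto the $L^2$-forms of type $(0,1)$.
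\end{lemma}

\begin{proof}
The integral $\int d\hat u\wedge d\hat v$ is the value on $[\Sigma]$ of the cup product of two classes in $H^1(G;\ell^2G)$. It vanishes because $\Sigma$ bounds. Terms involving $W^{1,2}(\Omega)$ vanish by the density of $C_c^\infty$. So $\A\perp*\A$.

The harmonic forms have dimension $2g-2$, and by Lemma \ref{half} those in $\A$ have dimension $g-1$. The Hodge decomposition gives the direct sum.

For $\alpha\in\A$ we have $\int\alpha\wedge\bar\alpha=0$, so $\|\alpha^{1,0}\|=\|\alpha^{0,1}\|$. Finally, a form $\alpha_1+*\alpha_2$ of type $(0,1)$ equals $(\alpha_1+i\alpha_2)^{0,1}$.
\end{proof}

\subsection{Clusters}

A union of components of $\Omega$ \emph{splits} $\A$ if multiplication by its indicator function preserves $\A$. A minimal nonempty union with this property is a \emph{cluster}. Let $\A(\hC)$ be the closure of $dC^\infty(\hC)$ in the $L^2$-forms on the Riemann sphere.

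\begin{theorem}\label{koebe}
The clusters partition $\Omega$. Each cluster $\Omega_0$ has an injective holomorphic map $f\colon\Omega_0\to\hC$, with image of full measure, such that $\A|_{\Omega_0}=f^*\A(\hC)$. Such a map is unique up to a M\"obius transformation.

Moreover, let $\Psi\in C^\infty(\hC)$, and extend $d(\Psi\circ f)$ by zero to $\Omega$. There are $h_n\in\B$ with $dh_n\to d(\Psi\circ f)$ in $L^2$ and $h_n\to\Psi\circ f$ almost everywhere on $\Omega_0$. They may be chosen equal to $\Psi\circ f$ on a given compact subset of $\Omega_0$.
\end{theorem}

\begin{proof}
Fix $x_0\in\Omega$. Let $s$ be a cutoff of $1/z$, where $z$ is a holomorphic coordinate centered at $x_0$. By Lemma \ref{lag} there is a unique $\alpha\in\A$ such that $\omega=ds+\alpha$ has type $(1,0)$. Away from $x_0$ the form $\omega$ is exact and holomorphic. Let $\Omega_0$ be the union of the components on which $\omega\not\equiv0$.

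Choose $v_n\in\B$ with $dv_n\to\alpha$, and put $f_n=s+v_n$. Add constants and pass to a subsequence. Then $f_n$ converges almost everywhere to a map $f\colon\Omega\to\hC$, which on each component is either a primitive of $\omega$ or identically $\infty$. We may assume that the first case holds at $x_0$. After changing $v_n$ on a compact set, $f_n=f$ on a disk $U\ni x_0$ on which $f$ is injective.

For smooth $\Psi$ on $\hC$ we have $\Psi\circ f_n\in\B$. Every exact 2-form on $\hC$ is a sum of forms $d\Psi\wedge d\Psi'$. So Lemma \ref{lag} gives a constant $\kappa_n$ with $\int_\Omega f_n^*\theta=\kappa_n\int_{\hC}\theta$ for all 2-forms $\theta$. Take $\theta$ to be the pullback of the unit area form under $z\mapsto z/r$, and let $r\to\infty$. The contribution of $U$ tends to $1$. That of $\Omega\setminus U$ is $O(r^{-2})$, since $df_n$ is square integrable there. Hence $\kappa_n=1$.

It follows that $f_n$ pushes its Jacobian measure on $\Omega\setminus U$ forward to Lebesgue measure on the compact set $\C\setminus f(U)$. The Jacobians converge in $L^1$ to $\frac i2\omega\wedge\bar\omega$, so the same statement holds for $f$. There is no mass at $\infty$. Therefore $f$ is nonconstant and holomorphic on each component of $\Omega_0$, and it takes almost every value exactly once on $\Omega_0$. Being open, it is injective there.

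By dominated convergence, $d(\Psi\circ f_n)\to d(\Psi\circ f)$ in $L^2$. A cutoff gives the required $h_n$. In particular $f^*\A(\hC)\subset\A$. The $L^2$-forms on $\Omega_0$ are the sum of $f^*\A(\hC)$ and $*f^*\A(\hC)$, and $\A$ is orthogonal to the second summand. So $\Omega_0$ splits $\A$, and $\A|_{\Omega_0}=f^*\A(\hC)$. By the uniqueness of $\omega$, every splitting set containing $x_0$ contains $\Omega_0$. Hence the sets $\Omega_0$ are the clusters, and they partition $\Omega$.

Suppose $f_1,f_2$ are two maps as in the statement. Normalize them to have a pole at $x_0$ with $f_1-f_2$ regular there. Let $k=1$ or $2$, and suppose that $f_1^k-f_2^k$ is regular at $x_0$. Taking $\Psi=z^k$ on a large disk shows that $d(f_1^k-f_2^k)\in\A$. This form has type $(1,0)$, so it is zero. The case $k=1$ shows that $f_1-f_2$ is locally constant, and we normalize it to vanish near $x_0$. The case $k=2$ then gives $(f_1-f_2)\,df_1=0$.
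\end{proof}

Fix a cluster $\Omega_0$, identified with $f(\Omega_0)$, and let $H\le G$ be its stabilizer. By uniqueness, $H$ acts by M\"obius transformations. It acts freely and properly on the dense open set $\Omega_0$, with compact quotient $\Sigma$. So $H$ is a torsion-free Kleinian group whose domain of discontinuity is $\Omega_0$.

The definition of a cluster does not involve the conformal structure, so $t$ permutes the clusters. After composing with an element of $G$, we assume that $t$ preserves $\Omega_0$ and $H$.

\section{A compact 3-manifold bounded by the fiber}\label{compact}

In this section we use the skew field $\D$ to exclude infinite generation and degenerate ends.

\begin{theorem}\label{N}
There is a compact irreducible atoroidal 3-manifold $N$ with $\pi_1N=H\le G$ and $\partial N=\Sigma\sqcup T$, where $T$ is a possibly empty union of incompressible tori. The preimage of $\Sigma$ in the universal cover of $N$ is $\Omega_0$. The map $\phi$ extends to a homeomorphism $\Phi$ of $N$ which induces $t$ on $H$.
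\end{theorem}

We use two facts about a finitely generated torsion-free Kleinian group with nonempty domain of discontinuity. Its hyperbolic manifold is the interior of a compact manifold \cite{Ag,CaG}. It also has finitely many nontrivial \emph{end subgroups}, those of the geometrically infinite ends, with the following property. A finitely generated subgroup is geometrically finite unless it contains a finite index subgroup of a conjugate of an end subgroup \cite{Can}.

\begin{proof}
\emph{Step 1: $H$ is finitely generated.}
Choose the lifts of the cells in $\Omega_0$. The module $Z$ splits along clusters, so its projection has entries in $\D\cap\N H$. By Lemma \ref{support} they lie in $\N A$ for a finitely generated $A\le H$. Enlarge $A$ so that the $A$-translates of the chosen cells form a union of components. This union splits $Z$, and hence $\A$. So $A=H$.

Let $N$ be the compactification of $\mathbb H^3/H$. It has $\Sigma$ as a boundary component.

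\emph{Step 2: cycles supported on small subgroups.}
Choose $n$ so that no end subgroup lies in $Q=\ker(G\to G_n)$. Since $G_n$ is torsion-free, every finitely generated subgroup of $H\cap Q$ is geometrically finite.

View $Z^\perp$ as a space of $\ell^2$-cycles on $\Omega$. For a finite set $E$ of $Q$-orbits of edges, let $Z_E^\perp$ consist of the cycles in $Z^\perp$ supported on $E$. By (D3), both $Z$ and $Z^\perp$ are generated by vectors with coefficients in $\D(Q)$ that are supported on finitely many $Q$-orbits. For $Z^\perp$, this shows that the union of the $Z_E^\perp$ is dense. For $Z$, it shows that each $Z_E^\perp$ is defined by linear equations over $\D(Q)$.

Suppose the orbits in $E$ have representatives in $\Omega_0$. Since $Z_E^\perp$ splits along clusters, its projection has entries in $\D(Q)\cap\N(H\cap Q)$. Apply Lemma \ref{support}. We find that the part of $Z^\perp$ on $\Omega_0$ is the closed span of cycles $z$ of the following kind: $z$ is supported on finitely many $A$-orbits of edges, for some geometrically finite $A\le H$.

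\emph{Step 3: such a $z$ annihilates every Dirichlet function $v$ on $H$.}
Represent $z$ by a Poincar\'e dual closed $L^2$-form $\zeta$, supported in the $A$-orbit of a compact subset of $\Omega_0$. It pairs trivially with $\A$, so it lies in $\A$. Hence it is an $L^2$-limit of forms $d\Psi$ with $\Psi\in C^\infty(\hC)$.

Remove cusp neighborhoods from the Kleinian manifold of $A$. This gives a compact manifold $N_A$ with $\partial N_A=S\cup C$, where $S$ is the truncated conformal boundary and $C$ consists of cusp annuli and tori. We may assume that $\zeta$ is supported over $S$.

Each smooth $\Psi$ defines a class in $H^1(N_A;\ell^2A)$. Indeed, for $x,y$ in the domain of discontinuity, the chordal distances satisfy
\[
\sum_{h\in A}d(hx,hy)^2=d(x,y)^2\sum_{h\in A}|h'(x)|\,|h'(y)|<\infty
\]
locally uniformly.

A class in $H^1(N_A,C;\ell^2A)$ restricts to a closed $L^2$-form $\beta$ on the domain of discontinuity of $A$, vanishing over the cusps. Since $S$ bounds in $(N_A,C)$, we have $\int d\Psi\wedge\beta=0$. Therefore $\int\zeta\wedge\beta=0$. As $C$ is $L^2$-acyclic, these relative classes are dense in the reduced cohomology of $N_A$. So $z$ annihilates the class of $v|_A$, as claimed.

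\emph{Step 4: the other boundary components are tori.}
Define $\B_H$ on $\Omega_0$ as we defined $\B$, with $H$ in place of $G$. Steps 2 and 3 show that $d\B_H\subset\A$. Hence the image of $H^1(N;\U H)\to H^1(\Sigma;\U H)$ has dimension at most $g-1$.

We claim that $H^1(N,\Sigma;\U H)=0$. Otherwise (D4) gives a nontrivial relative $\ell^2$-cocycle. Its primitive on the universal cover restricts to a locally constant function $k\in\B_H$. This function is not constant, since otherwise the primitive would be a constant plus an $\ell^2$-cochain vanishing over $\Sigma$. By truncation we may assume that $k$ is bounded.

For smooth $\Psi$, the estimate in Step 3 gives $\Psi\in\B_H$, and so $k\Psi\in\B_H$. By Lemma \ref{lag}, $\int k\,d\Psi\wedge d\Psi'=0$ for all smooth $\Psi,\Psi'$. Thus $k$ annihilates all exact 2-forms on $\hC$ and is constant. This contradiction proves the claim.

We conclude that $-\chi(N)\le b_1^{(2)}(H)\le g-1$. Since $2\chi(N)=\chi(\partial N)$, every other boundary component is a torus. These tori are the rank two cusps of $H$.

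\emph{Step 5: the monodromy.}
The automorphism $t$ of $H$ permutes the conjugacy classes of rank two cusp subgroups. It is compatible with the lift of $\phi$ to $\Omega_0$. As $N$ is aspherical, there is a homotopy equivalence of $N$ which induces $t$, equals $\phi$ on $\Sigma$, and is a homeomorphism on $T$. By Waldhausen's theorem \cite{Wa}, it is homotopic relative to the boundary to a homeomorphism.
\end{proof}

\section{Filling the cusps}\label{cusps}

In this section we assume that $W$ has the integral homology of a circle, and we transfer this property to $N$.

Call a $\Z[t^{\pm1}]$-module \emph{admissible} if it is annihilated by a polynomial with value $1$ at $t=1$. The property passes to subquotients, extensions and duals. An admissible module has no nonzero invariants or coinvariants. By the Wang sequence and Nakayama's lemma, $H_1(X)$ and $H_2(X)$ are admissible. Fix a symmetric polynomial $\Delta$ which annihilates both and has $\Delta(1)=1$.

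\begin{theorem}\label{fill}
There is a $\Phi$-invariant system of slopes on $T$ such that the Dehn filling $\hN$ has $H_1(\hN)$ admissible.
\end{theorem}

\subsection{Cocycles dual to arcs}

Let $B$ be a classifying space of $G$ containing $N$, and let $B_n$ be a classifying space of $G_n$. We regard maps to these spaces as inclusions. Define
\[
\cZ=\ker\{H^2(B,T;\Z G)\to H^2(B,T;\D)\}.
\]
This subgroup is $t$-invariant. Let $\varepsilon$ denote maps induced by augmentation. For $c\in\cZ$, let $a(c)\in H_1(N,\Sigma)$ be the Poincar\'e dual of $\varepsilon c|_{(N,T)}$.

\begin{lemma}\label{arcs}
The map $a\colon\cZ\to H_1(N,\Sigma)$ is onto.
\end{lemma}

\begin{proof}
Since $\pi_1N$ injects into $G$, the group $H^2(N,T;\Z G)=H_1(N,\Sigma;\Z G)$ injects into $H^2(\Sigma;\Z G)=H_0(\Omega)$. So it suffices, for distinct components $P,P'$ of $\Omega_0$, to find $c\in\cZ$ with $c|_\Sigma=[P]-[P']$.

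Choose a smooth $\Psi\colon\hC\to\C$ and a disk $D$ whose preimage consists of two disks. One should lie compactly in $P$ and map diffeomorphically with degree $1$. The other should lie compactly in $P'$ and map diffeomorphically with degree $-1$. Take $h_n$ from Theorem \ref{koebe}, equal to $\Psi$ on these disks, and write $h_n=\hat u_n+w_n$.

For $w\in\C$, let $c_w(\gamma_0,\gamma_1,\gamma_2)$ be the winding number about $w$ of the triangle with vertices $u_n(\gamma_i)$. The triangles in each $G$-orbit have finite total area. So for almost every $w$ the cocycle $c_w$ has finite support on each orbit, and it defines a class in $H^2(B;\Z G)$.

On a finite subcomplex of $B$, the cocycle $c_w$ takes only countably many values as $w$ varies. So for almost every $w$, its value is taken on a bounded set of parameters of positive measure. Averaging the angle cochain over this set gives a primitive of $c_w$. It is bounded by a constant times $|u_n(\gamma_0)-u_n(\gamma_1)|$, so it lies in $\ell^2$. Thus $c_w$ vanishes over $\D$ on every finite subcomplex, and hence on $B$.

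Let $P''$ be a component of $\Omega$, and let $\deg_{P''}(w)$ be its coefficient in $c_w|_\Sigma$. A compactly supported 2-form $\theta$ on $\C$ can be written as $d\Psi_1\wedge d\Psi_2$ with $\Psi_i$ Lipschitz. Since $\Psi_i(h_n)-\Psi_i(\hat u_n)\in W^{1,2}(\Omega)$,
\[
\int_\C\deg_{P''}\cdot\,\theta=\int_{P''}\hat u_n^*\theta=\int_{P''}h_n^*\theta .
\]
Fix a smaller disk $D'\Subset D$. Outside the two disks in $\Omega_0$, the total absolute Jacobian of $h_n$ over $D'$ tends to zero. This follows from the $L^1$-convergence of the Jacobians and the pointwise convergence on $\Omega_0$. Hence, for large $n$, we have $c_w|_\Sigma=[P]-[P']$ for a set of $w\in D'$ of positive measure.

Each component of the $G$-cover of $T$ is a flat plane. There closed $L^2$-forms are limits of forms in $dC_c^\infty$, so $\int\hat u_n^*\theta=0$. Therefore $c_w|_T=0$ for almost every $w$. Since $H^*(T;\D)=0$, the class $c_w$ lifts to $\cZ$.
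\end{proof}

\subsection{Descent to solvable quotients}

Let $V$ be a $\Q G_n$-module. The map $\pi^{(m+1)}\to H_1(\pi^{(m)};\Q)$ is zero. By the five term sequence, $\varinjlim_mH^i(B_m;V)\to H^i(X;V)$ is therefore bijective for $i=1$ and injective for $i=2$. So the direct limit in degree $2$ is a subspace of $H^2(B;V)$. We call its elements \emph{continuous}.

\begin{lemma}\label{cont}
For $c\in\cZ$, the image $c_n\in H^2(B;\Q G_n)$ is continuous for every $n$. It vanishes over $\D_n$ for almost all $n$.
\end{lemma}

\begin{proof}
By Lemma \ref{half}(1), $c_n|_X$ vanishes over $\D_n$ for almost all $n$. It is then the Bockstein of a class in $H^1(X;\D_n/\Q G_n)$. So it is the restriction of a unique continuous class $c_n'$, which vanishes over $\D_n$. Reducing coefficients gives compatible classes $c'_n$ for all $n$.

The difference $c_n-c_n'$ vanishes on $X$, so it is given by a homomorphism $d_n\colon\pi^{(\omega)}\to\Q G_n$. A loop $\gamma\in\pi^{(\omega)}$ bounds a $\D$-chain in $X$ by Lemma \ref{half}(2), and it bounds a disk in $B$. Together these form a cycle on which $c$ vanishes. For almost all $n$, both $c_n$ and $c_n'$ vanish on its specialization, so $d_n(\gamma)=0$. By compatibility, $d_n(\gamma)=0$ for all $n$.
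\end{proof}

\begin{lemma}\label{dual}
For $c\in\cZ$ we have $\Delta^2\varepsilon c=0$ in $H^2(B;\Z)$. If $a(c)$ dies in $H_1(B,\Sigma;\Q)$, then $\varepsilon c=0$ in $H^2(B;\Q)$.
\end{lemma}

\begin{proof}
By Lemma \ref{cont}, $\varepsilon c$ is rationally continuous. So $\Delta\varepsilon c$ is rationally zero and lies in $\operatorname{Ext}(H_1(B),\Z)$. This group is annihilated by $\Delta$.

The classes $c\cap[N]$ and $c\cap[X]$ in $H_1(B,\Sigma;\Q G)$ have the same boundary in $H_0(\Omega;\Q)$, so they are equal. Thus $\varepsilon c\cap[X]=a(c)$ in $H_1(B,\Sigma;\Q)=H_1(X,\Sigma;\Q)$. The second claim follows from Milnor duality and continuity.
\end{proof}

Let $T_1,\dots,T_k$ be the components of $T$. Define the $t$-invariant subspace
\[
\Lambda=\{y\in H^1(T;\Q):\ \delta y\in\varepsilon(\cZ\otimes\Q)\subset H^2(B,T;\Q)\}.
\]

\begin{lemma}\label{iso}
Suppose $\sum n_j[T_j]=0$ in $H_2(B_m;\Q)$ for every $m$. Then $\sum n_j\langle y\cup y',T_j\rangle=0$ for all $y,y'\in\Lambda$.
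\end{lemma}

\begin{proof}
Write $\delta y=\varepsilon c$ and $\delta y'=\varepsilon c'$. Choose $n$ so that each $\pi_1T_j$ injects into $G_n$, and so that $c_n,c_n'$ vanish over $\D_n$. Then $H^1(T;\Q G_n)$ and $H^*(T;\D_n)$ are zero, so Lemma \ref{cont} also holds relative to $T$. For large $m$, the classes $c_{n+1},c'_{n+1}$ are therefore defined on $(B_m,T)$, and the identities above hold there.

Represent their reductions by cocycles $c,c'\in C^2(B_m,T;\Q G_n)$. Choose $e,e'\in C^1(B_m,T;\D_n)$ with $\delta e=c$ and $\delta e'=c'$. Choose $b,b'\in C^1(B_m;\Q)$ representing $y,y'$ on $T$, with $\delta b=\varepsilon c$ and $\delta b'=\varepsilon c'$. Let $\xi$ be a 3-chain with $\partial\xi=\sum n_jT_j$. Then
\[
\sum n_j\langle y\cup y',T_j\rangle=\langle\varepsilon c\cup b',\xi\rangle-\langle b\cup\varepsilon c',\xi\rangle .
\]
Form cup products with the invariant pairing $(x,x')\mapsto\bar xx'$ on $\D_n$. Since $\bar e\cup e'$ vanishes on $T$, we have $\langle\bar c\cup e',\xi\rangle=\langle\bar e\cup c',\xi\rangle$.

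The 1-cycle $\xi\cap\bar c$ has a class in $H_1(B_m;\Q G_n)$ which comes from $H_1(B_m;\Q G_{n+1})$. That map is zero, so the cycle bounds a chain $S$. Hence $\langle\bar c\cup e',\xi\rangle=\langle c',S\rangle$ lies in $\Q G_n$. Its augmentation is
\[
\langle\delta b',\varepsilon S\rangle=\langle\varepsilon c\cup b',\xi\rangle .
\]
In the same way, $\langle\bar e\cup c',\xi\rangle$ has augmentation $\langle b\cup\varepsilon c',\xi\rangle$. So the two terms cancel.
\end{proof}

\subsection{Proof of Theorem \ref{fill}}

We first show that $\dim\Lambda\ge k$, using rational coefficients. Let $r_N$ and $r_B$ be the ranks of the maps from $H_1(T)$ to $H_1(N,\Sigma)$ and to $H_1(B,\Sigma)$. Let $I_N\supset I_B$ be the images of $H^1(N)$ and $H^1(B)$ in $H^1(T)$. By duality, $r_N=2k-\dim I_N$.

By Lemmas \ref{arcs} and \ref{dual}, the map $\delta\colon\Lambda\to H^2(N,T)$ has rank at least $r_N-r_B$. Its kernel contains $I_B$.

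Let $L_B\subset L_N$ be the images of $H^1(B)$ and $H^1(N)$ in $H^1(\Sigma)\oplus H^1(T)$. Then
\begin{align*}
g+r_B&=\dim L_B=\dim I_B+\dim(L_B\cap H^1(\Sigma)),\\
g+k&=\dim L_N=\dim I_N+\dim(L_N\cap H^1(\Sigma)).
\end{align*}
Thus $\dim I_B-r_B\ge\dim I_N-k$, and so $\dim\Lambda\ge\dim I_B+r_N-r_B\ge k$.

Next, let $q$ be $1$ or a prime power. Then $t^q-1$ is coprime to $\Delta$, so it is invertible on the continuous classes in $H^2(B;\Q)$. Hence Lemma \ref{iso} applies to every $t^q$-invariant function $j\mapsto n_j$.

The constant function shows that $\Lambda$ is Lagrangian. Each of the other functions acts diagonally on $H^1(T)$ and sends $\Lambda$ into $\Lambda^\perp=\Lambda$. By the Chinese remainder theorem, these functions separate the tori. So they generate all diagonal operators, and $\Lambda$ is a sum of lines $\Lambda_j\subset H^1(T_j)$. Fill $T_j$ along the slope annihilated by $\Lambda_j$. This system of slopes is invariant.

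Finally, $H^2(\hN;\Z)$ is the quotient of $H^2(N,T;\Z)$ by $\delta(\Lambda\cap H^1(T;\Z))$. Each element of $H^2(N,T;\Z)$ is the restriction of $\varepsilon c$ for some $c\in\cZ$. By Lemma \ref{dual}, $\Delta^2\varepsilon c=\delta y$ for an integral class $y$, and $y\in\Lambda$ by definition. So $H_1(\hN,\Sigma)=H^2(\hN)$ is admissible.

The mapping torus of $\phi$ bounds a homology circle, so it has the homology of $S^1\times S^2$. Thus $H_1(\Sigma)$ is admissible, and hence so is $H_1(\hN)$. \qed

\section{Replacing pieces by handlebodies}\label{handle}

In this section we prove a purely 3-dimensional statement. Let $N$, $\Phi$ and $\hN$ be as in the conclusions of Theorems \ref{N} and \ref{fill}, and write $t$ for $\Phi_*$. By duality, $H_1(\Sigma)$ and all $H_2(\hN;\F_p)$ are admissible.

\begin{theorem}\label{hb}
The map $\phi$ extends over a handlebody. Suppose moreover that $F\subset\Sigma$ is an invariant subsurface with one boundary circle, and that $F$ is compressible in $N$. Then $\phi|_F$ extends over a nontrivial compression body with connected inner boundary.
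\end{theorem}

We recall the characteristic decomposition \cite{JS,Jo,CM}. Let $N'$ be compact, irreducible and atoroidal. Let $R\subset\partial N'$ be incompressible, with components of negative Euler characteristic, and with complement a union of incompressible annuli and tori. Then there is a family of disjoint annuli with boundary in $R$, preserved up to isotopy by every homeomorphism of $(N',R)$. It cuts $N'$ into pieces of three types:
\begin{itemize}
\item[(I)] $I$-bundles over surfaces of negative Euler characteristic, meeting $R$ in the horizontal boundary;
\item[(II)] solid tori and thickened boundary tori, meeting $R$ in parallel annuli;
\item[(III)] pieces $Y$ such that every homeomorphism of $(Y,Y\cap R)$ is isotopic to a periodic one.
\end{itemize}
The property in (III) comes from hyperbolization and Mostow rigidity for the double.

\subsection{Reduction to incompressible boundary}

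\begin{lemma}\label{sep}
Let $Y$ be an invariant compact 3-dimensional submanifold of the interior of $\hN$, with connected complement. Then $H_1(Y,\partial Y)$ is admissible, and each component of $Y$ has connected boundary.
\end{lemma}

\begin{proof}
By excision, $H_1(Y,\partial Y)$ is a quotient of $H_1(\hN)$. It maps onto $\ker\{H_0(\partial Y)\to H_0(Y)\}$. If this kernel is nonzero, then it has nonzero coinvariants.
\end{proof}

Let $C\subset N$ be the characteristic compression body of $\Sigma$, or of $F$. It is invariant after an isotopy \cite{Bo}. Apply Lemma \ref{sep} to the complement of $C$ and a collar of $\Sigma$. Each closed component of the inner boundary of $C$ is then the whole boundary of a component $\hN_i$, and it is incompressible in the unfilled part $N_i$.

The homology of these surfaces is a subquotient of $H_1(\Sigma)$. So $H_1(\hN_i)$ is admissible for the return map. None of the surfaces is a torus: the return map would preserve a line in its homology, and so would have eigenvalue $\pm1$.

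If each $\hN_i$ can be replaced equivariantly by a handlebody, both statements of Theorem \ref{hb} follow. So we may assume that $\Sigma$ is incompressible in $N$, and we need only prove the first statement.

\subsection{Assigning annuli to pieces}

Decompose $N$ with $R=\Sigma$, and fill the tori of $T$ in each piece. Pieces of type (II) become solid tori. Periodic maps of pieces of type (III) extend periodically over the fillings. By Lemma \ref{sep}, every piece has connected boundary. After replacing annuli by pairs of parallel copies, we may assume that no power of $\Phi$ exchanges the sides of an annulus.

Let $\cT$ be the quotient of the dual graph by $\Phi$. It is a tree, since $H_1(\cT;\Q)$ is a quotient of the coinvariants of $H_1(\hN;\Q)$. For a vertex $v$, let $N_v$ be the union of the pieces in its orbit.

An edge $e$ is \emph{flipped} if the return map of its annuli exchanges their boundary circles. Otherwise it is \emph{ordinary}. Let $c_e$ be the sum of the cores in the orbit. This is an invariant class on the annuli, integrally if $e$ is ordinary and modulo $2$ if $e$ is flipped.

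Let $e$ be ordinary, and cut $\Sigma$ along its two orbits of boundary circles. The quotient of the dual graph has two edges, and it is a tree by the same argument. An end vertex gives a subsurface which lies on one side of $e$ and is bounded by one of the two orbits. So $c_e$ is null-homologous on that side, which we call the \emph{far side}. Assign $e$ to its endpoint on the other side. Let $\cO_v$ be the set of ordinary edges assigned to $v$.

\begin{lemma}\label{assign}
\begin{enumerate}
\item The classes $c_e$, $e\in\cO_v$, are independent in $H_1(N_v;\F_p)$ for every prime $p$.
\item The boundary of each piece of $N_v$ remains connected after the annuli of $\cO_v$ are removed.
\item Each flipped edge can be assigned to one of its endpoints so that, for every $v$, all $c_e$ assigned to $v$ are independent in $H_1(N_v;\F_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $\hN$ along some set of edges. Suppose an invariant class on their annuli dies in every complementary region. By Mayer--Vietoris it lies in the image of the admissible module $H_2(\hN;\F_p)$, so it is zero. Cutting along $\cO_v$ gives (1).

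Suppose (2) fails. Then for some $p$ there is a nonconstant $\F_p$-valued function $h$ on the set of components such that $h\circ t-h$ is constant, where $t$ is the return map. The boundary of the corresponding 2-chain is a nonzero invariant relation among the cores. This contradicts (1).

For (3), let $V_v$ be the quotient of $H_1(N_v;\F_2)$ by the $c_e$ with $e\in\cO_v$. A flipped edge defines an element of $\bigoplus V_v$, with one term at each endpoint. We claim these elements are independent.

Given a relation, restrict it to a connected component of the union of the edges involved. At each vertex $v$ of that component, add edges of $\cO_v$ to obtain a relation in $H_1(N_v;\F_2)$. Since $\cT$ is a tree, the far sides of the added edges are complementary regions. The resulting class contradicts the first paragraph.

Now expand the exterior product of these independent elements. Any nonzero term gives the required assignment.
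\end{proof}

\subsection{Refilling}

We replace each piece by a handlebody with the same boundary. The return map should extend over it, and the cores of the assigned annuli should be part of a free basis, up to conjugacy.

This will complete the proof. Indeed, orient each annulus toward the piece to which it is assigned. The dual graph has no directed cycle, because $\cT$ is a tree. Up to homotopy the new manifold is a union of roses and annuli, and each annulus is attached at one end to a petal of its own. Choose a piece all of whose remaining annuli are assigned to it, collapse those annuli to arcs from their petals, and repeat. So the new manifold is homotopy equivalent to a graph, and it is a handlebody.

\emph{Type (I).} The base is not closed, since otherwise $H_1(\hN,\Sigma)=\Z/2$. The sum of all its boundary curves is zero modulo $2$. By Lemma \ref{assign}(3), some boundary curve is not assigned, so the assigned ones are part of a basis. We keep the piece.

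\emph{Type (II).} If no annulus is assigned, we keep the piece. Otherwise Lemma \ref{assign}(3) shows that exactly one edge is assigned, and that its cores are not meridians.

This edge has only one annulus on each solid torus. For an ordinary edge this is Lemma \ref{assign}(2). For a flipped edge, the return map reverses the cyclic order of the annuli. So the orbit has at most two members, and their number is odd.

The return map preserves two distinct slopes, so it acts on homology by $\pm1$. We refill with a solid torus whose meridian meets the core once.

\emph{Type (III).} Let $Y$ be the piece, and let $\Gamma$ be the finite cyclic group generated by its periodic return map. Consider the orbifold $O=\partial Y/\Gamma$, with its monodromy homomorphism to $\Gamma$. The singular arcs of $Y/\Gamma$ pair the cone points of $O$, with opposite monodromies in each pair.

The assigned ordinary cores project to disjoint simple closed curves $c_1,\dots,c_r$ with connected complement. The assigned flipped cores project to disjoint arcs $k_1,\dots,k_s$, each joining two cone points of order $2$.

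\emph{Claim 1: $O$ has genus $r$.}
Take generalized $1$-eigenspaces of $t$ in the rational Mayer--Vietoris sequence of the decomposition. The dimensions of these eigenspaces in the $H_1(N_v;\Q)$ add up to the number of ordinary edges. By Lemma \ref{assign}(1), the one at $v$ has dimension at least $|\cO_v|$, so equality holds. For our piece this says $b_1(Y/\Gamma)=r$. The genus of $O$ is at most $b_1(Y/\Gamma)$ and at least $r$.

\emph{Claim 2: if $s>0$, some cone point of order $2$ lies on no $k_i$.}
For the underlying spaces, $H_1(Y/\Gamma,O)$ is a quotient of the coinvariants of $H_1(Y,\partial Y)$. So it is zero by Lemma \ref{sep}, and $H_1(Y/\Gamma;\F_2)$ has dimension $r$. The $c_i$ form a basis of it, because their transfers to $Y$ are independent.

If the claim fails, the $k_i$ and the singular arcs of order $2$ form a cycle modulo $2$. Its transfer is the sum of the assigned flipped cores, since each lift of a singular arc is counted twice. This sum then lies in the span of the assigned ordinary cores, contrary to Lemma \ref{assign}(3).

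By Claim 2 there are arcs $\beta_i$, missing the $c_j$, such that $\beta_1k_1\cdots\beta_sk_s$ is an embedded path starting at a cone point of order $2$. Compress $O$ along the boundaries of neighborhoods of the $\beta_i$. These curves have trivial monodromy. The remaining surface $O'$ has genus $r$, and it retains a cone point of order $2$ if $s>0$. By Claim 1 and Lemma \ref{assign}(2), the group $\Gamma$ is generated by the monodromies of the $c_j$ and of the small loops $\gamma_q$ about the cone points of $O'$.

Choose disjoint simple closed curves $d_i\subset O'$, where $d_i$ meets $c_i$ once and misses the other $c_j$. Dehn twists in the complement of the $c_j$ change the classes of the $d_i$ by
\[
\sum_js_{ij}c_j+\sum_qu_{iq}\gamma_q ,
\]
where $(s_{ij})$ is any symmetric integer matrix and $(u_{iq})$ is any integer matrix. We use this freedom to give all $d_i$ trivial monodromy, one prime at a time. If some $\gamma_q$ generates the $p$-part of $\Gamma$, solve for the $u_{iq}$. Otherwise some $c_j$ generates it; solve for $s_{ij}$ with $i\ne j$, and then for $s_{jj}$.

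Compress along the $d_i$. Then compress around disjoint arcs joining the remaining cone points in opposite pairs. What remains is a union of spheres, each with zero or two cone points. Lift all these compressions to $\partial Y$ and cap off with balls. We obtain a handlebody over which $\Gamma$ extends.

For each lift of $k_i$, choose a lift of the disk around $\beta_i$ that meets it. For each lift of $c_i$, choose a lift of the disk bounded by $d_i$ that meets it. Order the cores as the lifts of $k_1,\dots,k_s,c_1,\dots,c_r$. Each chosen disk meets its own core once and misses all later cores. Cutting along the disks in order shows that the cores are part of a free basis. This proves Theorem \ref{hb}. \qed

\section{Doubling a concordance}\label{double}

In this section we prove Theorem \ref{main}. The knots $J_i$ need not be fibered, so we remove them from the boundary by doubling.

\subsection{The double and its product regions}

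Let $V$ be the exterior of a concordance from $K$ to $J=J_1\#\cdots\#J_m$. The exterior $E(J)$ is the union of the $E(J_i)$ and $D_m\times S^1$, where $D_m$ is a disk with $m$ holes. Let $W$ be the double of $V$ along $\bigcup_iE(J_i)$.

The boundary of $W$ is a surface bundle. Its fiber $\Sigma$ contains the fiber $F$ of $K$ and a mirror copy $\bar F$. Inside these lie the fibers $F_j$ of the $K_j$ and their mirror copies $\bar F_j$. The monodromy is freely isotopic to a pseudo-Anosov map on each $F_j$ and $\bar F_j$. It is the identity on the complement $\Sigma_0$ of these subsurfaces.

The infinite cyclic cover $X$ consists of two copies of the infinite cyclic cover $\widetilde V$, glued along the infinite cyclic covers $\widetilde E_i$ of the $E(J_i)$. By Mayer--Vietoris, $W$ is a filling. Let $N$ and $\Phi$ be given by Theorem \ref{N}.

\begin{lemma}\label{pages}
Suppose that all $F_j$ and $\bar F_j$ are incompressible in $N$. Then there are disjoint products in $N$ joining each $F_j$ to some $\bar F_{j'}$.
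\end{lemma}

\begin{proof}
Cut $N$ along disks with boundary in $\Sigma_0$ until this surface becomes incompressible. These disks are invariant up to isotopy, since $\phi$ fixes their boundaries and $N$ is irreducible. Consider the components that meet the $F_j$ or $\bar F_j$. Apply the characteristic decomposition, where $R$ is obtained from the boundary by removing neighborhoods of all $\partial F_j$ and $\partial\bar F_j$ and discarding annuli and tori.

A pseudo-Anosov map preserves no family of essential nonperipheral curves and is not periodic. So $F_j$ is a horizontal boundary component of a piece of type (I). This $I$-bundle is a product, because $\chi(F_j)$ is odd. The monodromy is pseudo-Anosov on the other end too, so that end is another $F_k$ or some $\bar F_k$.

If it is $F_k$, the product gives an orientation reversing homeomorphism $E(K_j)\to E(K_k)$ that preserves the fiber class. By Gordon--Luecke \cite{GL}, $K_k=-K_j$, contrary to hypothesis.
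\end{proof}

\subsection{Proof of Theorem \ref{main}}

First regard $J$ as a single summand, and use primes for the objects in this case. The double $W'$ is a homology circle, so Theorems \ref{fill} and \ref{hb} apply to $N'$. The knot $K$ is minimal, being a sum of minimal prime knots with no cancelling pair \cite[Theorem 1.13]{AR}. The same holds for its mirror image. By Theorem \ref{hb}, $F$ and $\bar F$ are incompressible in $N'$. This has two consequences.

\begin{itemize}
\item[(a)] The groups $\pi_1F$ and $\pi_1\bar F$ inject into $G'$, because $\pi_1N'\le G'$.
\item[(b)] The map $H_1(F;\Q)\to H_1(\widetilde V;\Q)$ is injective.
\end{itemize}

To see (b), consider the kernel of the map
\[
H_1(F;\Q)\oplus H_1(\bar F;\Q)\to H_1(X';\Q)=H_1(G';\Q).
\]
It has half dimension by Milnor duality. By Lemma \ref{pages} it contains the graph of an isomorphism $H_1(F;\Q)\to H_1(\bar F;\Q)$, so it equals that graph. Thus $H_1(F;\Q)$ injects into $H_1(X';\Q)$, and this map factors through $H_1(\widetilde V;\Q)$.

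Now return to the double $W$ along the separate summands. The quotient map $W\to W'$ induces a homomorphism $G\to G'$. By (a), the $F_j$ and $\bar F_j$ are incompressible in $N$, so Lemma \ref{pages} applies.

The product joining $F_j$ to $\bar F_{j'}$ gives a path $a_j$ in $X$ from $F_j$ to $\bar F_{j'}$ with the following property. For each loop $x$ in $F_j$ there is a loop $\bar x$ in $\bar F_{j'}$ such that $x=a_j\bar xa_j^{-1}$ in $G$.

The path $a_j$ runs from one copy of $\widetilde V$ to the other. So its algebraic crossing numbers with the $\widetilde E_i$ add up to $1$. Choose $i=\sigma(j)$ with nonzero crossing number.

Cut $X$ along $\widetilde E_i$ and glue $\Z$ copies of the result in a chain. This is an abelian cover of $X$, so loops in $\pi^{(\omega)}$ are rationally null-homologous in it. Hence the lifts of $x$ and $\bar x$ at the two ends of a lift of $a_j$ are rationally homologous. They are separated by a copy of $\widetilde E_i$. By Mayer--Vietoris, the lift of $x$ is homologous to a rational cycle in that copy.

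Project to $X$ and fold onto $\widetilde V$. We find that the image of
\[
H_1(\widetilde E_i;\Q)\to H_1(\widetilde V;\Q)
\]
contains the image of $H_1(F_j;\Q)$ whenever $\sigma(j)=i$. By (b), the module $\bigoplus_{\sigma(j)=i}H_1(F_j;\Q)$ is a $\Q[t^{\pm1}]$-submodule of a quotient of the rational Alexander module of $J_i$. Taking orders shows that $\prod_{\sigma(j)=i}\Delta_{K_j}$ divides $\Delta_{J_i}$ over $\Q$. Alexander polynomials are primitive, so it also divides over $\Z$. \qed

\begin{thebibliography}{COT}
\bibitem[Ag]{Ag} I. Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.
\bibitem[AR]{AR} I. Agol and Q. Ren, \emph{Ribbon concordance of fibered knots and compressions of surface homeomorphisms}, arXiv:2603.10884.
\bibitem[Ba]{Ba} K. Baker, \emph{A note on the concordance of fibered knots}, J. Topol. 9 (2016).
\bibitem[Bo]{Bo} F. Bonahon, \emph{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).
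\bibitem[BP]{BP} M. Bourdon and H. Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003).
\bibitem[CaG]{CaG} D. Calegari and D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).
\bibitem[Can]{Can} R. Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology 35 (1996).
\bibitem[CM]{CM} R. Canary and D. McCullough, \emph{Homotopy equivalences of 3-manifolds and deformation theory of Kleinian groups}, Mem. Amer. Math. Soc. 172 (2004).
\bibitem[CG1]{CG1} A. Casson and C. Gordon, \emph{Cobordism of classical knots}, Progr. Math. 62 (1986).
\bibitem[CG2]{CG2} A. Casson and C. Gordon, \emph{A loop theorem for duality spaces and fibred ribbon knots}, Invent. Math. 74 (1983).
\bibitem[Cha]{Cha} J. C. Cha, \emph{Amenable $L^2$-theoretic methods and knot concordance}, arXiv:1010.1058.
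\bibitem[COT]{COT} T. Cochran, K. Orr and P. Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003).
\bibitem[Co]{Co} P. M. Cohn, \emph{Skew fields}, Cambridge Univ. Press, 1995.
\bibitem[Do]{Do} J. Dodziuk, \emph{De Rham--Hodge theory for $L^2$-cohomology of infinite coverings}, Topology 16 (1977).
\bibitem[Gi]{Gi} P. Gilmer, \emph{Ribbon concordance and a partial order on $S$-equivalence classes}, Topology Appl. 18 (1984).
\bibitem[Go]{Go} C. Gordon, \emph{Ribbon concordance of knots in the 3-sphere}, Math. Ann. 257 (1981).
\bibitem[GL]{GL} C. Gordon and J. Luecke, \emph{Knots are determined by their complements}, J. Amer. Math. Soc. 2 (1989).
\bibitem[JS]{JS} W. Jaco and P. Shalen, \emph{Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. 21 (1979).
\bibitem[JL]{JL} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376 (2020).
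\bibitem[Jo]{Jo} K. Johannson, \emph{Homotopy equivalences of 3-manifolds with boundaries}, Lecture Notes in Math. 761, 1979.
\bibitem[Le]{Le} J. Levine, \emph{Invariants of knot cobordism}, Invent. Math. 8 (1969).
\bibitem[Li]{Li} C. Livingston, \emph{The concordance genus of knots}, Algebr. Geom. Topol. 4 (2004).
\bibitem[L\"u]{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
\bibitem[Mi]{Mi} J. Milnor, \emph{Infinite cyclic coverings}, Conference on the Topology of Manifolds, 1968.
\bibitem[Mis]{Mis} F. Misev, \emph{On families of fibred knots with equal Seifert forms}, Comm. Anal. Geom. 29 (2021).
\bibitem[Miy]{Miy} K. Miyazaki, \emph{Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. 341 (1994).
\bibitem[St]{St} R. Strebel, \emph{Homological methods applied to the derived series of groups}, Comment. Math. Helv. 49 (1974).
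\bibitem[Wa]{Wa} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).
\end{thebibliography}

\end{document}
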